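\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=cyan,linkcolor=blue]{hyperref}

\newcommand{\ep}{\epsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\vol}{{\rm vol}}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Sharp volume bounds for drilling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest volume gained by drilling a simple closed geodesic of length at most $\ell$ out of a given closed hyperbolic 3-manifold has order $\ell^{3/2}$. The upper bound comes from a universal estimate that needs no tube radius. The lower bound disproves the linear bound conjectured by Bridgeman.
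\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic 3-manifold, always assumed orientable, and let $\gamma\subset M$ be a geodesic link, that is, a finite disjoint union of simple closed geodesics. Then $M-\gamma$ has a complete hyperbolic metric of finite volume (see \cite{Ko,A}), and this volume exceeds $\vol(M)$. Bridgeman \cite{B} conjectured that the excess is at most linear in the length $\ell$ of $\gamma$. We prove that this fails in every $M$, and that the correct order of growth is $\ell^{3/2}$.

\subsection*{Upper bounds}
For $x\in\gamma$, let $\nu(x)$ be the number of components of the preimage of $\gamma$ in $\mb{H}^3$ that meet the closed unit ball about a lift of $x$.

\begin{thmA}
\label{thm:upper}
There is a universal constant $c>0$ such that every geodesic link $\gamma$ in a closed hyperbolic 3-manifold $M$ satisfies
\[
\vol(M-\gamma)\le\vol(M)+c\int_\gamma\sqrt{\nu}.
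\]
\end{thmA}

\begin{corA}
\label{cor:upper}
There is a universal constant $c>0$ with the following property. Suppose that $\gamma$ has length $\ell$ and an embedded tube of radius $R\le1$, and put $s=\min\{1,{\rm sys}(M)\}$. Then
\[
\vol(M-\gamma)\le\vol(M)+c\min\left\{\frac{\ell}{R},\frac{\ell^{3/2}}{\sqrt{s}}\right\}.
\]
\end{corA}

Upper bounds for $\vol(M-\gamma)$ go back to Bridgeman \cite{B}, Agol \cite{A}, and Agol, Storm, Thurston, and Dunfield \cite{AST}. Short geodesics are treated by Hodgson and Kerckhoff \cite{HK}. The best general estimate known to us is Viaggi's bound $c\ell/R$ \cite{V}, which is the first half of Corollary \ref{cor:upper}. The second half does not depend on how close $\gamma$ comes to itself. In a fixed manifold it is, up to a constant, never weaker than the first, because the tube has volume at least $\pi\ell R^2$.

\subsection*{Lower bounds}
The exponent $3/2$ cannot be lowered in any manifold, even for connected $\gamma$.

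\begin{thmA}
\label{thm:lower}
There is a universal constant $c>0$ with the following property. For every closed hyperbolic 3-manifold $M$ and every $\ell$ large enough in terms of $M$, there is a simple closed geodesic $\gamma\subset M$ of length at most $\ell$ with
\[
\vol(M-\gamma)\ge c\,\frac{\ell^{3/2}}{\sqrt{\vol(M)}}.
\]
\end{thmA}

The existence of infinitely many simple closed geodesics in every $M$ was only recently established, by Luo and Markovi\'c \cite{LM} and by Han and Yang \cite{HY}. We use the counting theorem of \cite{HY}.

Our constants are not explicit, and we make no claim about the optimality of the dependence on $s$. We do not treat cusped $M$, nor the filling estimate of \cite{V}.

\subsection*{On the proofs}
The main step for Theorem \ref{thm:upper} is that the complement of $n$ straight chords in a tetrahedron can be cut into homotopically trivial parts with total complexity $O(n^{3/2})$. The tool is the polynomial partitioning of Guth and Katz \cite{GK} and Guth \cite{Gu}. The closest result of this kind is due to Aronov and Sharir \cite{AS}, who remove the depth cycles among $n$ lines with $O(n^{3/2}{\rm polylog}\,n)$ cuts. We avoid logarithmic losses by overlaying partitions of geometrically decreasing degrees, each of which spreads out the singularities of the previous ones.

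The passage from a stratification to a cycle follows Gromov \cite{Gr2} and Alpert and Katz \cite{AK}. The idea of using the sigma invariant to obtain an additive error is Viaggi's \cite{V}.

For Theorem \ref{thm:lower} we show that $\vol(M-\gamma)$ is bounded below by a multiple of the number of disjoint balls in which $\gamma$ resembles a fixed periodic packing of rods. This is a coarse relative of the local positivity criteria for simplicial volume of Connell and Wang \cite{CoW}. A suitable random geodesic has about $\ell^{3/2}$ such balls.

\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$, and $A\asymp B$ if also $B\lesssim A$.

\subsection{Simplicial volume and scalar curvature}
Let $\|\cdot\|$ denote simplicial volume and let $v_3$ be the volume of the regular ideal tetrahedron. If $X$ is a cusped hyperbolic 3-manifold with compact core $\bar X$, then the double of $\bar X$ has simplicial volume $2\vol(X)/v_3$, and every Dehn filling $Y$ of $X$ has $v_3\|Y\|\le\vol(X)$; see \cite{Gr1,So} and \cite[Chapter 6]{Th}. We also use the following consequence of Perelman's work.

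\begin{thm}
\label{thm:sigma}
Every closed orientable Riemannian 3-manifold $(Q,g)$, with scalar curvature $S_g$, satisfies
\[
v_3\|Q\|\le\int_Q\left(|S_g|/6\right)^{3/2}{\rm dvol}_g.
\]
\end{thm}

Indeed, by \cite[Proposition 93.10]{KL}, either $\|Q\|=0$ or the sigma invariant of $Q$ is $-6(v_3\|Q\|)^{2/3}$. By H\"older's inequality, the sigma invariant is at least $-(\int|S_g|^{3/2})^{2/3}$; see \cite[Proposition 2.2]{V}.

\subsection{Decompositions}
Fix a link $\gamma\subset M$ with hyperbolic complement $X=\mb{H}^3/\Gamma$, and a closed tubular neighborhood $N$ of $\gamma$.

\begin{dfn}
Let $W$ be a compact oriented manifold of dimension 2 or 3 with a map to $M$. A \emph{decomposition} of $W$ is a finite stratification by connected manifolds, compatible with $\partial W$ and with some triangulation, in which every stratum is \emph{small}. This means that it is mapped into $N$, or else that it is mapped into $X$ and trivially on $\pi_1$. The strata are called vertices, edges, faces and pieces. The \emph{size} is the number of incidences between edges and faces, counted with multiplicity.
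\end{dfn}

We describe a decomposition of a surface by its 1-skeleton $G$ and denote its size by $|G|$. The following observation lets us change a decomposition along a boundary.
\begin{itemize}
\item[(C)] If $G'$ refines a decomposition $G$ of a closed surface $S$, then the collar $S\times[0,1]$, mapped to $M$ through $S$, has a decomposition of size $\lesssim|G'|$ which is $G$ at one end and $G'$ at the other.
\end{itemize}
The interior strata are the products $\sigma\times(0,1)$, for $\sigma$ a stratum of $G$. We will attach and insert such collars without changing notation.

Let $\mc{V}$ be the union of $\mb{H}^3$ and the parabolic fixed points of $\Gamma$. By a \emph{chain} we mean an integral oriented chain in the full simplex on $\mc{V}$, modulo $\Gamma$. Simplices with a repeated vertex are zero. A 3-cycle is \emph{fundamental} if its straightening represents the fundamental class of $X$ relative to the cusps.

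\begin{lem}
\label{lem:cycle}
A decomposition of $M$ yields a fundamental cycle. The number of simplices contributed by a piece is $\lesssim$ the number of incidences between edges and faces on its boundary. A piece which is a tetrahedron disjoint from $N$, with unsubdivided boundary, contributes only the simplex on its own vertices.
\end{lem}

\begin{proof}
Pull the stratification back to the universal cover of $X$, completed along $\gamma$. Each component of the preimage of $N$ determines a parabolic point. We attach a chain $[\sigma]$ to each lifted stratum, equivariantly and by induction on the dimension.

A vertex outside $N$ gives itself, and a vertex in $N$ gives its parabolic point. Any other stratum mapped into $N$ gives $0$. The remaining strata lift homeomorphically, so their lifts are permuted freely and have finite boundaries. For these, let $[\sigma]$ be the cone on $[\partial\sigma]$ from an equivariantly chosen point of $\mc{V}$. Then $\partial[\sigma]=[\partial\sigma]$, so the sum over the pieces is a cycle.

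As the full simplex on $\mc{V}$ is acyclic, changing the cone points or refining the stratification changes this cycle by a boundary. Refining to a triangulation shows that it is fundamental. The count is immediate, since an edge gives at most two simplices. For an unsubdivided simplex, we choose the cone point among its vertices.
\end{proof}

\subsection{Generic arrangements}
We use affine coordinates $(x,y,t)$ on $\mb{R}^3$. The $y$-direction is \emph{vertical}, $t$ is \emph{time}, and a \emph{slice} is a level set of $t$. A finite family $\mc{F}$ of real polynomials of prescribed degrees is \emph{generic} if its coefficients are algebraically independent over $\mb{Q}$. Its \emph{surfaces} are the zero sets $Z(f)$. Its \emph{curves} are the double curves $\{f=g=0\}$ and, for $\deg f\ge2$, the polar curves $\{f=\partial_yf=0\}$. The following are standard properties of generic families.
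\begin{itemize}
\item[(A1)] The surfaces are smooth and meet transversally, at most three at a time. The curves are smooth, and $t$ is a Morse function on each surface and each curve. The surfaces, the curves and $t$ have only finitely many topological local models.
\item[(A2)] The complex projective closure of each curve is a smooth complete intersection. It is therefore irreducible, and its ideal is generated by its two equations. In particular, a polynomial of degree less than $\deg f-1$ and $\deg g-1$ cannot vanish on such a curve unless it is zero.
\item[(A3)] A vertical line meets a polar curve in at most two points.
\end{itemize}
For (A3), note that having three distinct double roots is a condition of codimension three, while there is only a two-parameter family of vertical lines.

Our families will contain four affine functions defining a tetrahedron $\Delta$, and we only look inside $\Delta$. A \emph{cell} is a component of the complement of the surfaces in $\Delta$. Its closure is a manifold with corners, and each point lies in at most eight such closures. An \emph{event} is a point of one of the following kinds:
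\begin{itemize}
\item a point where a curve meets a surface not involved in its definition;
\item a critical point of $t$ on a curve;
\item a zero on a curve of the polynomial $\xi(x)\xi(\xi(t))-\xi(t)\xi(\xi(x))$, unless this polynomial vanishes identically on the curve. Here $\xi$ is the cross product of the gradients of the two equations.
\end{itemize}
Critical points of $t$ on a surface are events of the second kind. The third kind contains the inflection points of the projection to the $(x,t)$-plane. The events cut the curves into \emph{branches}. Each branch projects to the graph of a convex or concave function of $t$, so a vertical plane in general position meets it at most twice.

Suppose that the sum of the degrees is $\lesssim D$. By B\'ezout's theorem, a curve $C$ carries $\lesssim D\deg C$ events. The curves involving $f$ have total degree $\lesssim D\deg f$. Hence
\begin{equation}
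\label{eq:events}
\#\{\text{events on }Z(f)\}\lesssim D^2\deg f.
\end{equation}

\section{From cycles to volume}

By Breslin \cite{Br}, there is a compact family of nondegenerate hyperbolic tetrahedra of circumradius less than $1/4$ such that every closed hyperbolic 3-manifold of injectivity radius at least $10$ has a geodesic triangulation with tetrahedra in this family. We enlarge the family slightly, so as to allow small perturbations, and call such triangulations \emph{thick}.

\begin{pro}
\label{pro:additive}
Let $\mc{T}$ be a thick triangulation of $M$. Suppose that $X=M-\gamma$ has a fundamental cycle consisting of the tetrahedra of $\mc{T}$ that miss $\gamma$ and of $m$ further simplices. Then $\vol(X)-\vol(M)\lesssim m$.
\end{pro}

\begin{proof}
Call the tetrahedra of $\mc{T}$ in the cycle \emph{old} and the others \emph{new}. Glue them along cancelling pairs of faces, pairing adjacent old tetrahedra as in $M$. No nontrivial element of $\Gamma$ preserves a finite subset of $\mc{V}$ with at least two points. So the result $P$ is a closed oriented pseudomanifold which is a manifold away from its vertices.

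We give $P$ a piecewise hyperbolic metric. Old tetrahedra keep their shapes, and all other edges get length $1$. Each face not belonging to an old tetrahedron is replaced by the cone on its boundary, with added edges of length $1$. All triangles now have circumradius at most $1$. So we can replace each new tetrahedron by the cone on its boundary, with added edges of length $2$. This produces $\lesssim m$ new tetrahedra, from a compact family of nondegenerate shapes. The metric is singular only along their edges and vertices.

Remove the ball of a small universal radius $\rho$ about each vertex of a new tetrahedron, and let $Q$ be the double of what remains. (Compare the doubling of truncated tetrahedra in \cite{CT}.) Straightening maps $P$ with degree one to the end compactification of $X$. The link of a removed vertex goes into a cusp or into a small ball, and in both cases it can be homotoped into $\partial\bar X$. Thus $Q$ maps with degree one to the double of $\bar X$, and
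\[
2\vol(X)\le v_3\|Q\|.
\]

It remains to smooth the metric. Near a removed vertex it is ${\rm d}r^2+\sinh^2(r)g_\Sigma$, where $g_\Sigma$ is a spherical cone metric. Multiply it by a fixed positive function of $r$, equal to $\sinh^{-2}(r)$ near $r=\rho$ and to $1$ for $r\ge2\rho$. The metric becomes a product near the boundary, so the double is singular only along closed curves, the doubled edges.

Near such a curve, of cone angle $\alpha$, the metric comes from a smooth rotationally symmetric model by letting the angle vary in $\mb{R}/\alpha\mb{Z}$. The model depends only on the length of the edge and has uniformly bounded geometry. By a radial cutoff in Fermi coordinates, we make it the product of a flat cone and a circle in a tube of universal radius. Now replace the tip of the cone by a smooth disc of revolution with bounded curvature and area $\lesssim\alpha$. For bounded $\alpha$ this is possible by compactness, as $\alpha$ is bounded below. For large $\alpha$, let the circumference decrease exponentially until it is about $1$, and then cap off.

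Only boundedly many old tetrahedra meet at any vertex. Hence the cone angles sum to $\lesssim m$, and the new tetrahedra together with all the modified regions have volume $\lesssim m$. There the curvature is bounded. The rest of $Q$ lies in two copies of the old tetrahedra and has $S_g=-6$. Theorem \ref{thm:sigma} now gives $v_3\|Q\|\le2\vol(M)+O(m)$.
\end{proof}

\section{Polynomial partitions}

Let $D$ be a power of two and put $D_k=2^{-k}D$. A polynomial $f$, and also its polar curve, has \emph{class} $k$ if $D_{k+1}<\deg f\le D_k$. For a cell $U$, let $v(U)$ be the number of events in $\bar U$.

\begin{lem}
\label{lem:partition}
Let $\Delta$ be a tetrahedron and let $F$ be a polynomial of degree at most $D$. There are affine coordinates and a generic family $\mc{F}$, containing the four affine functions that define $\Delta$ and an arbitrarily small perturbation of $F$, with the following properties.
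\begin{enumerate}
\item There are $\lesssim k+1$ polynomials of class $k$. In particular, the sum of the degrees is $\lesssim D$.
\item Every slice of the closure of a cell contains $\lesssim k+1$ points of polar curves of class $k$.
\item $\sum_Uv(U)^{5/4}\lesssim D^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose coordinates in which the four affine functions are generic, and perturb $F$ to a generic polynomial of degree $D$. We add polynomials in stages $k=0,\dots,\log_2D$.

Let $d_i\asymp2^{i/3}$ be the least degree for which the space of polynomials has dimension greater than $2^{i-1}$. At stage $k$, let $m$ be the largest index with $d_m<D_{k+1}$, or $m=0$ if there is none. Then $2^m\asymp D_k^3$. We will add polynomials $g_i,q_i$ of degree $d_i$, for $1\le i\le m$. They have class greater than $k$, only $O(1)$ of them lie in any one class, and their degrees sum to $\lesssim D_k$. This gives (1). It also shows that class $k$ is complete when stage $k$ begins.

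At each stage we will also replace $t$ by $t+\ep x$, with $\ep$ small and transcendental over all coefficients chosen so far. This preserves genericity and the polar curves, and moves the events continuously. The properties obtained below are open conditions, so they survive the later stages.

\emph{The choice of the $g_i$.} Let $C$ be the union of the polar curves of class $k$. It has degree $\lesssim(k+1)D_k^2$. The critical points of $t$ and the faces of $\Delta$ cut $C\cap\Delta$ into $\lesssim(k+1)D_k^3$ closed arcs on which $t$ is monotone.

We follow Guth \cite{Gu}. Let $g_i$ range over a sphere $S^{2^{i-1}}$ in a linear space of polynomials of degree at most $d_i$. For $w\in\{\pm1\}^m$ and $\delta>0$ put
\[
I_\delta(w)=\sum_{\text{arcs }\alpha}\min\Big\{1,\ \delta^{-1}\max\big\{0,\ \max_\alpha\min_iw_ig_i\big\}\Big\}.
\]
By (A2), no $g_i$ vanishes on a polar curve of class $k$. So $C$ contains $\lesssim(k+1)D_k^3$ zeros of $\prod g_i$, and therefore $\sum_wI_\delta(w)\lesssim(k+1)D_k^3$.

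According to \cite[Theorem 1.2]{Gu}, continuous functions $\phi_a$ on $\prod_{i\le m}S^{2^{i-1}}$, indexed by $a\in\{0,1\}^m-\{0\}$, have a common zero if $\phi_a$ is multiplied by $(-1)^{a_i}$ under the $i$-th antipodal map. Apply this to $\phi_a=\sum_wI_\delta(w)\prod_iw_i^{a_i}$. At a common zero, $I_\delta(w)$ is independent of $w$, and hence is $\lesssim k+1$. Passing to a limit as $\delta\to0$, we find $g_1,\dots,g_m$ such that each open sign region $\{w_ig_i>0\text{ for all }i\}$ meets $\lesssim k+1$ arcs. If $m=0$, this holds trivially.

Now replace $t$ by $t+\ep x$. For small $\ep$, each arc meets each slice in at most three points, counted with multiplicity, because the only critical points of $t$ on it were nondegenerate and at its ends. We choose $\ep$ so that two zeros of $\prod g_i$ on $C\cap\Delta$ lie in the same slice only if they lie on the same vertical line. By (A3) and (1), a slice then contains $\lesssim k+1$ of these zeros. Consequently each \emph{closed} sign region meets each slice in $\lesssim k+1$ points of $C\cap\Delta$, counted with multiplicity. By compactness and Rolle's theorem, this bound persists under small perturbations of the $g_i$ and of $t$. The closure of a cell lies in a closed sign region, so (2) follows.

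\emph{The choice of the $q_i$.} Let $E_k$ be the set of events created by the polynomials added at stage $k-1$, and let $E_0$ be the set of initial events. The last stage adds nothing, so these sets account for all events. By \eqref{eq:events}, $|E_k|\lesssim2^{-k}D^3$.

As in \cite{GK}, use the polynomial ham sandwich theorem to choose, successively, nonzero $q_i$ of degree at most $d_i$ bisecting the parts of $E_k$ in the $2^{i-1}$ open sign regions of $q_1,\dots,q_{i-1}$. Let $E_{k,i}$ consist of the points of $E_k$ at which $q_i$ is the first to vanish, and let $E_{k,m+1}$ consist of those at which none vanishes. Each closed sign region of $q_1,\dots,q_m$ contains at most $2^{1-i}|E_k|$ points of $E_{k,i}$. Once the sets $E_{k,i}$ are fixed, this too is an open condition. We finish the stage by perturbing the $g_i$ and $q_i$ to generic polynomials of degree $d_i$.

Put $u=2^{i/3}/D$. We claim that
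\[
|E_{k,i}|\lesssim u\log(2+1/u)\,D^3.
\]
For $i=m+1$ this holds because $u\asymp2^{-k}$. Let $i\le m$. By (1), the polynomials of degree at most $d_i+1$ have total degree $\lesssim d_i\log(2+D/d_i)$, so \eqref{eq:events} gives the required bound for the events on their surfaces. By (A2), every other event lies on a curve on which the unperturbed $q_i$ does not vanish identically. These curves contain $\lesssim d_iD^2$ zeros of $q_i$, and the claim follows.

Since $2^{1-i}|E_k|\lesssim u^{-3}$, we obtain
\[
\sum_U|E_{k,i}\cap\bar U|^{5/4}\lesssim|E_{k,i}|\,u^{-3/4}\lesssim u^{1/4}\log(2+1/u)\,D^3.
\]
Thus $U\mapsto|E_{k,i}\cap\bar U|$ has $\ell^{5/4}$-norm $\lesssim u^{1/6}D^{12/5}$. For fixed $k$, the values of $u$ form a geometric progression bounded by $O(2^{-k})$. Summing the norms over $i$ and then over $k$ proves (3).
\end{proof}

\section{Decompositions of straight tangles}

Let $\Delta\subset M$ be a geodesic tetrahedron, viewed in the Klein model. Suppose that $\gamma\cap\Delta=\mc{L}\cap\Delta$, where $\mc{L}$ is a union of $n\ge1$ lines in general position, all meeting $\Delta$. We need a polynomial $F$ of degree at most $D\asymp\sqrt n$, with $D$ a power of two, such that
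\begin{equation}
\label{eq:tubes}
\mc{L}\cap\Delta\subset\{F<0\}\quad\text{and}\quad\{F\le0\}\cap\Delta\subset N.
\end{equation}
By Hartshorne and Hirschowitz \cite{HH}, $n$ general lines in $\mb{CP}^3$ impose independent conditions on forms of degree $d$ as soon as $\binom{d+3}{3}\ge n(d+1)$. Their ideal sheaf is then $(d+1)$-regular, hence generated in degree $d+1$. So $\mc{L}$ is the common zero set of real polynomials $p_j$ of degree $\lesssim\sqrt n$, and we take $F=\sum p_j^2-\eta$ with $\eta>0$ small. Apply Lemma \ref{lem:partition}, with a perturbation so small that \eqref{eq:tubes} still holds.

Let $Z\subset\Delta$ be the union of the surfaces. From each event, follow every level arc of $t$ in $Z$ until it first meets a branch or an event, and call these arcs \emph{rays}. The events, branches and rays form a graph $G$ with $\lesssim D^3$ edges.

The components of $Z-G$ are discs, by the usual argument for trapezoidal decompositions. On such a component $(x,t)$ are local coordinates, so its level sets are unions of open arcs. No such arc ends at an event, since it would then be a ray. Hence nearby arcs end on the same two branches, and the component is swept out by an interval of arcs. By \eqref{eq:tubes}, these discs and the edges of $G$ are small.

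\begin{lem}
\label{lem:cell}
Let $U\subset\{F>0\}$ be a cell with boundary $S$, and put $v=v(U)$. Suppose that each slice of $\bar U$ contains at most $h$ points of polar curves, where $h\ge1$. Then $\bar U$ has a decomposition which restricts to $G\cap S$ on the boundary and has size
\[
\lesssim|G\cap S|+v\,(h^4+\log v).
\]
\end{lem}

\begin{proof}
\emph{Step 1: forgetting branches.} Call a branch in $S$ a \emph{contour} if, at its points, $x$ has a local extremum along the level curves of $S$. Polar branches are contours. A double branch is a contour when the vertical components of its two inner normals have opposite signs, and these signs are constant along the branch. Away from the contours and events, $(x,t)$ are local topological coordinates on $S$.

Let $\mc{B}$ be a set of branches in $S$ which are not contours. Form a graph $T(\mc{B})$ from the events in $S$, the contours, the branches in $\mc{B}$, and the rays drawn in $S$ from every event until they first meet one of these. As above, its faces are discs, and its size is $\lesssim v$. If $\mc{B}_0$ consists of all branches in $S$ which are not contours, then $G\cap S$ refines $T(\mc{B}_0)$.

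We now sample at random, in the manner of Clarkson and Shor \cite{CS}. Given $\mc{B}_r$, keep each of its branches independently with probability $1/2$ to obtain $\mc{B}_{r+1}$. A ray meets each branch at most once. So the expected number of branches of $\mc{B}_r$ crossed by a ray of $T(\mc{B}_{r+1})$ is at most one. By Markov's inequality, some choice has $|\mc{B}_{r+1}|\le\frac34|\mc{B}_r|$ and at most four crossings per ray on average. Then $T(\mc{B}_r)\cup T(\mc{B}_{r+1})$ is a common refinement of size $\lesssim v$.

After $\lesssim1+\log v$ steps, $\mc{B}_r$ is empty. By (C), it suffices to find a decomposition of $\bar U$ of size $\lesssim vh^4$ whose boundary refines $T(\emptyset)$.

\emph{Step 2: blocks.} Cut $\bar U$ along each component of a slice of $\bar U$ that contains an event. The remaining components, which we call \emph{blocks}, are products $\Sigma\times I$ over open time intervals, where $\Sigma$ is a compact connected planar surface. Each end of a block accumulates at an event. By (A1), only boundedly many ends accumulate at any one event, so there are $\lesssim v$ blocks.

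Consider a slice $\Sigma$ of a block. Its corners have interior angles less than $\pi$. So the local extrema of $x$ on $\partial\Sigma$ at which $\Sigma$ is not locally convex are polar points, and there are at most $h$ of them. The number of the other extrema exceeds their number by $2\chi(\Sigma)\le2$. Hence $\partial\Sigma$ consists of at most $2h+2$ arcs on which $x$ is strictly monotone. In particular, the block meets $\lesssim h$ contours, and $\Sigma$ has $\lesssim h$ \emph{holes}, that is, bounded complementary components in its plane.

\emph{Step 3: vertical planes.} The holes lie in $\Delta$, by convexity, and $\mc{L}$ misses $\bar U$. So a line of $\mc{L}$ which meets a hole at one time of $I$ meets it at all times of $I$. For each hole meeting $\mc{L}$, choose one such line and take the vertical plane through it. We translate these planes slightly into general position. They still meet their holes at all times, because $\mc{L}$ has positive distance from $\bar U$.

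Cut the block along these $\lesssim h$ planes. Cut it also along its slices at the times when two of the planes cross, or one of them crosses a contour. A plane meets a contour at most twice, so there are $\lesssim h^2$ such times. Between consecutive times, the vertical lines in the slices and the ends of the monotone boundary arcs do not pass each other. So the resulting pieces are products. In each of these time intervals, $\lesssim h$ planes meet $\lesssim h$ monotone arcs. The block therefore contributes $\lesssim h^4$ to the size, including the traces of the planes on its two ends.

We check that the pieces are small. The fundamental group of a piece is normally generated by simple closed curves in one of its slices. Such a curve bounds a disc in its plane which misses all the chosen vertical planes. This disc consists of points of $\Sigma$ and of entire holes. Those holes miss the chosen planes, so they miss $\mc{L}$. Thus the disc lies in $X$.

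A loop in a lower stratum can be pushed into an adjacent piece, so all strata are small. Finally, add the contours and events to the boundary graph. It then refines $T(\emptyset)$, since the rays lie in the slices removed in Step 2.
\end{proof}

Next we prescribe a decomposition of $\partial\Delta$ which depends only on the individual faces. By Chazelle and Welzl \cite{CW}, any $k$ points in the plane in general position have a spanning tree with straight edges such that every line crosses $\lesssim\sqrt k$ edges. For a face $\Phi$ of $\Delta$, take such a tree on $\gamma\cap\Phi$ and one corner of $\Phi$. Let $\tau_\Phi$ be its union with $\partial\Phi$, with the $\lesssim n^{3/2}$ self-crossings made into vertices. This graph is connected and contains $\gamma\cap\Phi$ among its vertices. So it is a decomposition of $\Phi$, of size $\lesssim n^{3/2}$.

\begin{pro}
\label{pro:tangle}
The decompositions $\tau_\Phi$ extend to a decomposition of $\Delta$ of size $\lesssim n^{3/2}$.
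\end{pro}

\begin{proof}
Decompose $Z$ by $G$. The cells in $\{F<0\}$ lie in $N$ and are already small. To the other cells we apply Lemma \ref{lem:cell}.

Let $j(U)$ be the largest class of a polynomial which vanishes somewhere on $\bar U$. By Lemma \ref{lem:partition} (2), we can take $h(U)\lesssim(j(U)+1)^2$. If $\bar U$ meets $Z(f)$, then the minimum of $t$ on $\bar U\cap Z(f)$ is attained at an event. By \eqref{eq:events} and Lemma \ref{lem:partition} (1), there are therefore $\lesssim(j+1)2^{-j}D^3$ cells with $j(U)=j$. Using $vh^4\le v^{5/4}+h^{20}$ and Lemma \ref{lem:partition} (3), we see that the total size is
\[
\lesssim D^3+\sum_Uv(U)^{5/4}+\sum_j(j+1)^{41}2^{-j}D^3\lesssim D^3.
\]

On a face $\Phi$, the graph $G$ consists of algebraic curves of total degree $\lesssim D$ and, by \eqref{eq:events}, of $\lesssim D^2$ straight rays. So it crosses $\tau_\Phi$ at $\lesssim nD+D^2\sqrt n$ points. The two decompositions of $\partial\Delta$ have a common refinement of size $\lesssim n^{3/2}$, and we conclude by (C).
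\end{proof}

\section{Proof of Theorem \ref{thm:upper}}

Both sides of the inequality are multiplicative under finite covers, because $\nu$ is computed in $\mb{H}^3$. By residual finiteness, we may assume that $M$ has injectivity radius at least $10$. Choose a thick triangulation $\mc{T}$ transverse to $\gamma$, and let $n_\Delta$ be the number of chords of $\gamma$ in the tetrahedron $\Delta$.

The diameter of $\Delta$ is at most $1/2$. So each of its chords lies in a unit arc of $\gamma$ which stays within distance $1/2$ of $\Delta$ and on which $\nu\ge n_\Delta$. These $n_\Delta$ arcs are disjoint, and every point is within distance $1/2$ of only boundedly many tetrahedra. Hence
\[
\sum_\Delta n_\Delta^{3/2}\lesssim\int_\gamma\sqrt\nu.
\]

Move the points where $\gamma$ crosses the faces slightly, and straighten the chords again. This isotopy puts the chords of every tetrahedron in general position. Take $N$ so thin that it misses every simplex that misses $\gamma$. Choose $\tau_\Phi$ once for each face $\Phi$ of $\mc{T}$; faces missing $\gamma$ are not subdivided.

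Proposition \ref{pro:tangle} extends these choices over every tetrahedron that meets $\gamma$. By Lemma \ref{lem:cycle}, $M-\gamma$ has a fundamental cycle consisting of the tetrahedra that miss $\gamma$ and of $\lesssim\sum n_\Delta^{3/2}$ further simplices. Proposition \ref{pro:additive} completes the proof.\qed

\begin{proof}[Proof of Corollary \ref{cor:upper}]
The lifts counted by $\nu(x)$ have disjoint tubes of radius $R$, each of which occupies volume $\gtrsim R^2$ in a fixed ball of radius $3$. So $\nu\lesssim R^{-2}$.

Each of these lifts also has length at least $2$ in the concentric ball of radius $2$. Cover this ball by boundedly many balls of diameter less than the Margulis constant. The deck transformations which identify a given point of a small ball with other points of it lie in a cyclic group, whose generator has translation length at least $s$. So the ball of radius $2$ projects to $M$ with multiplicity $\lesssim1/s$, and $\nu\lesssim\ell/s$. Both bounds now follow from Theorem \ref{thm:upper}.
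\end{proof}

\section{From rod packings to volume}

Let $\Lambda\subset\mb{R}^3$ be the union of the pairwise disjoint lines
\[
\{x\text{ odd},\ y\text{ even}\},\qquad\{y\text{ odd},\ z\text{ even}\},\qquad\{z\text{ odd},\ x\text{ even}\}.
\]
They bisect the six faces of the cube $[-1,1]^3$ and turn it into a combinatorial dodecahedron, as in Thurston's description of the Borromean orbifolds \cite[Chapter 13]{Th}. Glue copies of this cube in the pattern of the tiling of $\mb{H}^3$ by right-angled dodecahedra. The result $\mb{E}$ is the universal cover of $\mb{R}^3$ branched with order two along $\Lambda$.

The cone angles of $\mb{E}$ are $4\pi$, so it is CAT(0). It is quasi-isometric to $\mb{H}^3$, so it is Gromov hyperbolic, and hence uniformly visible \cite[Proposition III.H.1.4]{BH}. Fix $o_0\in\mb{E}$ over the origin. We can then fix $K\ge1$ so that every geodesic segment at distance at least $K/2$ from $o_0$ subtends an angle less than $\pi/25$ at $o_0$. We also arrange that $\Lambda$ is transverse to the spheres of radii $10K$ and $11K$ about the origin.

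\begin{dfn}
An embedded ball $B(p,10K\lambda)\subset M$ is \emph{$\ep$-good at scale $\lambda$} if, in some normal coordinates at $p$ rescaled by $1/\lambda$, the chords of $\gamma$ in it are in bijection with the chords of $\Lambda$ in $B(0,10K)$, and corresponding chords are $\ep$-close.
\end{dfn}

\begin{pro}
\label{pro:criterion}
There are universal $\ep,\lambda_0>0$ with the following property. If a geodesic link $\gamma\subset M$ has $m$ disjoint $\ep$-good balls at some scale $\lambda\le\lambda_0$, then $\vol(M-\gamma)\gtrsim m$.
\end{pro}

\begin{proof}
Regard $M$ as an orbifold with isotropy of order two along $\gamma$. Spheres in $M$ separate, so there are no bad 2-suborbifolds. By \cite[Corollary 1.3]{BLP}, this orbifold has a manifold cover $Y$ of some finite degree $k$. The pulled back metric has cone angles $4\pi$ along geodesics, so the universal cover $\tilde Y$ is CAT(0). As $Y$ is a Dehn filling of a $k$-fold cover of $M-\gamma$, it suffices to prove that $\|Y\|\gtrsim km$.

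Let $O\subset\tilde Y$ be the preimage of the centers of the good balls. It consists of $km$ orbits of $\pi_1(Y)$. Put $r=K\lambda$.

\emph{Step 1: the geometry near $O$.} For $\ep$ and $\lambda_0$ small, we claim the following.
\begin{itemize}
\item[(i)] A geodesic segment at distance at least $r$ from $o\in O$ subtends an angle less than $\pi/6$ at $o$.
\item[(ii)] Every ball of radius $3r$ contains $\lesssim1$ points of $O$.
\end{itemize}
The ball $B(o,9r)$ is convex, hence simply connected. So it is isometric to the corresponding ball in the universal orbifold cover of the good ball. The analogous statement holds in $\mb{E}$. As $\ep,\lambda\to0$, the rescaled good ball and its chords are carried to the model by homeomorphisms which are the identity near the center and have bilipschitz constants tending to $1$. These homeomorphisms lift. Two points of $O$ within distance $6r$ lie over the same center, so (ii) follows.

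Geodesics in a CAT(0) space are unique, so geodesics and their angles at $o$ converge to those of the model. Hence, for small $\ep$ and $\lambda$, a segment in $\bar B(o,r)$ at distance at least $r/2$ from $o$ subtends an angle less than $\pi/24$.

Now take any segment as in (i) and project it radially to the sphere of radius $r$ about $o$. By Alexandrov's lemma, the comparison angles at $o$ of the parts of any subdivision of the segment sum to at most $\pi$. So the projected path has length at most $\pi r$. Divide it into four arcs of length less than $r$. Their chords lie in $\bar B(o,r)$ and stay at distance at least $r/2$ from $o$. This proves (i).

\emph{Step 2: a sum of angles.} Given $y,y',y''\in\tilde Y$, let $A$ be the set of $o\in O-\{y',y''\}$ within distance $r$ of both $[y,y']$ and $[y,y'']$. We claim that
\begin{equation}
\label{eq:angles}
\sum_{o\in A}\angle_o(y',y'')^2\lesssim1.
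\end{equation}
By (ii), $A$ is finite. Let $o^*\in A$ be farthest from $y$, and put $s(o)=d(y,o^*)-d(y,o)$. By (ii) again, for each $j\ge0$ only $\lesssim1$ points of $A$ have $jr\le s(o)<(j+1)r$.

Suppose that $s(o)\ge10r$. Then the point of $[y,y']$ nearest to $o^*$ lies between $y'$ and the point nearest to $o$. By convexity, $[o,y']$ passes within $2r$ of $o^*$, and likewise so does $[o,y'']$. Since $d(o,o^*)\ge s(o)$, comparison gives $\angle_o(y',y'')\lesssim r/s(o)$. Now \eqref{eq:angles} follows from the convergence of $\sum j^{-2}$.

\emph{Step 3: a bounded cocycle.} For $o\in O$, let $u_o(y)\in T_o\tilde Y$ be the unit vector pointing to $y$, with $u_o(o)=0$. Fix a smooth rotationally invariant 3-form $\omega$ on $\mb{R}^3$ of integral $1$, supported in the ball of radius $1/10$. Let $c_o(y_0,\dots,y_3)$ be the integral of $\omega$ over the affine simplex with vertices $u_i=u_o(y_i)$. Each $c_o$ is a bounded cocycle. We show that $\sum_o|c_o(y_0,\dots,y_3)|\lesssim1$.

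We may ignore the points $o$ which are among the $y_i$. If $c_o\ne0$, then two of the $u_i$, say $u_0$ and $u_1$, make an angle of at least $\pi/3$. By (i), $o$ is within $r$ of $[y_0,y_1]$. For $j=2,3$, we can write $\{0,1\}=\{a,b\}$ so that $\angle(u_a,u_j)\ge\pi/6$. Then $o$ is within $r$ of both $[y_a,y_b]$ and $[y_a,y_j]$. Moreover, the distance from $u_j$ to the line through $u_0$ and $u_1$ is at most $\theta_j=\angle_o(y_b,y_j)$. Hence
\[
|c_o|\lesssim\theta_2\theta_3\le\theta_2^2+\theta_3^2.
\]
There are boundedly many choices of indices, so \eqref{eq:angles} gives the bound.

Thus $c=\sum_oc_o$ is an invariant cocycle of norm $\lesssim1$. Evaluate $c_o$ on the lift of a fine triangulation of $Y$. The simplices outside a small ball about $o$ contribute nothing, because the vectors $u_o$ at their vertices are close together on the unit sphere. The other simplices form a chain whose boundary winds once about the support of $\omega$, so they contribute $1$ in total. Therefore $\langle c,[Y]\rangle=km$, and $\|Y\|\gtrsim km$.
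\end{proof}

\section{Proof of Theorem \ref{thm:lower}}

Write $V=\vol(M)$ and set
\[
\lambda=\sqrt{2V/\ell},\qquad T=(\log\lambda)^2,\qquad n=\left\lfloor\frac{V}{\lambda^2T}\right\rfloor.
\]
All asymptotics are for fixed $M$ and $\ell\to\infty$. Choose $\asymp V/\lambda^3$ disjoint balls of radius $11K\lambda$ in $M$, each with normal coordinates. Let $\sigma_1,\dots,\sigma_n$ be geodesic segments of length $T$, with independent initial vectors distributed by the normalized Liouville measure.

\emph{The segments produce many good balls.} Fix one of the balls, $B$, with center $p$. The Liouville measure is invariant under the geodesic flow. So the expected number of passages of $\sigma_i$ through $B$ is $(a+o(1))T\lambda^2/V=(a+o(1))/n$, where $a>0$ is universal. Similarly, for each of the $k$ chords of $\Lambda$ in $B(0,11K)$, the expected number of passages in a fixed small neighborhood of that chord, after rescaling, is $(a_j+o(1))/n$ with $a_j>0$ universal. The probability that $\sigma_i$ has an endpoint in $B$ is $o(1/n)$.

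Repeated passages are negligible. Given a passage through a lift of $B$, the probability of going on to meet another lift at distance $\rho$ is $O(\lambda^2e^{-2\rho})$. There are $O(e^{2\rho})$ lifts within distance $\rho$. So the expected number of pairs of passages by the same segment is $O(T^2\lambda^4)=o(1/n)$.

Call $B$ \emph{successful} if exactly $k$ segments meet it, each in one chord, and these chords lie one in each of the $k$ neighborhoods. By independence, the probability of success tends to the universal constant $p_0=e^{-a}\prod a_j>0$, uniformly in $B$. Hence, with probability at least $p_0/3$, a proportion of at least $p_0/2$ of the balls is successful.

\emph{Closing up.} By the specification property of the geodesic flow \cite{Bo}, there is $L_0=L_0(M)$ with the following property. Some closed geodesic $\gamma$ of length at most $L=n(T+L_0)$ consists of $n$ arcs which follow the $\sigma_i$ within distance $1$, in the universal cover, and $n$ connecting arcs of length at most $L_0$. We take the first such $\gamma$ in a fixed enumeration. Note that $L=(1+o(1))nT\le\ell$.

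By hyperbolic geometry, $\gamma$ is $O(\lambda^2)$-close to $\sigma_i$ except within distance $2\log(1/\lambda)$ of the ends of $\sigma_i$. The remaining parts of $\gamma$ and of the $\sigma_i$ form $O(n)$ arcs of length $O(\log(1/\lambda))$. The number of balls they meet is
\[
O\big(n\lambda^{-1}\log(1/\lambda)\big)=o(\lambda^{-3}).
\]
If the $k$ neighborhoods were chosen small enough, then every other successful ball contains a concentric $\ep$-good ball for $\gamma$ at scale $\lambda$. So, with probability at least $p_0/3$, there are $\gtrsim V/\lambda^3$ disjoint good balls.

\emph{Simplicity.} Replace $\gamma$ by the underlying primitive geodesic. Han and Yang \cite[Theorem 1.1]{HY} prove that, for some $\delta>0$, there are only $O(e^{(2-\delta)L})$ primitive nonsimple closed geodesics of length at most $L$. The probability that $\sigma_i$ follows a given one within distance $1$ for its whole length is $O(Le^{-2T})$. As $\log L=o(T)$, independence shows that $\gamma$ is nonsimple with probability at most
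\[
O\big(e^{(2-\delta)L}\big)\cdot\big(O(Le^{-2T})\big)^n=e^{-(\delta-o(1))L},
\]
which tends to $0$.

For large $\ell$ there is therefore a simple closed geodesic $\gamma$ of length at most $\ell$ with $\gtrsim V/\lambda^3$ disjoint good balls. By Proposition \ref{pro:criterion},
\[
\vol(M-\gamma)\gtrsim\frac{V}{\lambda^3}\asymp\frac{\ell^{3/2}}{\sqrt V},
\]
which proves Theorem \ref{thm:lower}.\qed

\end{document}
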